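\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{qn}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\pG}{\partial G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\sM}{\mathsf M}
\newcommand{\sV}{\mathsf V}
\newcommand{\sk}{\mathsf k}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Kol}{Kol}

\begin{document}

\title[Gaussian fluctuations in hyperbolic FPP]{Gaussian Fluctuations for First Passage Percolation on Hyperbolic Groups}
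\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for the first passage time between two vertices at distance $n$ in a Gromov-hyperbolic graph of bounded degree, uniformly in the two vertices. This answers a question of Basu and Mj that goes back to Benjamini and Zeitouni. The weights may have atoms, and the only integrability required is that passage times have finite variance. With a third moment the error has the optimal order $n^{-1/2}$. On a non-elementary hyperbolic group, the variance per unit length converges to a constant in almost every boundary direction. We also show that, unless the group is virtually free, the velocity fails to exist on a residual set of directions. The proofs rest on a coalescence estimate which needs no moment assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In first passage percolation (FPP) the edges of a graph receive i.i.d.\ non-negative weights, and one studies the least weight $T(x,y)$ of a path from $x$ to $y$, together with the paths that attain it. Most of the theory concerns $\Z^d$; see \cite{Kes}. On Gromov-hyperbolic graphs the first results are due to Benjamini and Zeitouni \cite{BZ} and to Benjamini and Tessera \cite{BT}. Basu and Mj \cite{BM22} then treated Cayley graphs of hyperbolic groups, with atomless weights having sub-Gaussian tails. For a word geodesic ray $(x_n)$ from the identity, they proved that $\E T(1,x_n)/n$ converges to a constant velocity in almost every direction, and that $\Var T(1,x_n)$ is of order $n$ in every direction. They also proved that FPP geodesic rays in a fixed direction coalesce. The last two results need only an exponential moment. Later work has concerned geodesic trees, exceptional directions and the location of the coalescence point \cite{BM24,BM26}, and geodesics in graphs with weaker hyperbolicity \cite{JQ}. To our knowledge the limit law of the fluctuations has remained open. We determine it in this paper.

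Here is an informal account of the results. The graph $\Ga$ is hyperbolic and has bounded degree. The weight distribution $\rho$ is any law on $[0,\infty)$ which is not a point mass and whose atom at $0$, if there is one, is subcritical (see Section \ref{s:fpp}). In items (2) and (3), $\Ga$ is a Cayley graph of a non-elementary hyperbolic group $G$, and $\nu$ is a Patterson--Sullivan measure on $\pG$.

\begin{enumerate}
\item {\bf Central limit theorem with the optimal rate:} If passage times have finite variance, then $\Var T(x,y)$ is comparable to $n=d(x,y)$, and
$$\frac{T(x,y)-\E T(x,y)}{\sqrt{\Var T(x,y)}}$$
is asymptotically standard Gaussian, uniformly in $x,y$. If they have a moment of order $p\in(2,3]$, the Kolmogorov distance to the Gaussian is $O(n^{1-p/2})$ (Theorem \ref{t:clt}). This strengthens the linear variance theorem \cite[Theorem 8.1]{BM22} and answers \cite[Question 9.1]{BM22}, where the conjecture is traced to \cite{BZ}. The moment hypothesis is needed even to state the result. The exponent cannot be improved, since on a tree $T(x,y)$ is a sum of $n$ i.i.d.\ variables. The closest earlier limit theorems concern graphs in which all paths are confined to a tube: one-dimensional periodic graphs \cite{Ahl} and thin cylinders \cite{CD}.

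\item {\bf Velocity and limiting variance:} If passage times have finite mean, then $T(1,x_n)/n$ converges almost surely to a constant $v$ in $\nu$-almost every direction. If they have finite variance, then $\Var T(1,x_n)/n$ converges to a constant $\sigma^2>0$ in $\nu$-almost every direction (Theorem \ref{t:vel}). Almost sure convergence was anticipated, with a sketch of a different proof, in \cite[Appendix B]{BM22}. For the convergence of the means, see also the law of large numbers of Cantrell and Sert \cite{CS} for subadditive functions.

\item {\bf Directions without a velocity:} Basu and Mj asked for which groups the velocity can exist and be continuous on all of $\pG$ \cite[Question 9.2]{BM22}. It can do so on free groups, for suitable generating sets. We show that it never does when $G$ is not virtually free: for every generating set, the velocity fails to exist on a residual set. Moreover, for a uniformly chosen endpoint at distance $n$, the fluctuations of $T$ around $vn$ are then Gaussian with variance strictly larger than $\sigma^2n$ (Theorem \ref{t:rigid}).
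\end{enumerate}

All three results come from an estimate on geodesics, which has a further consequence.

\begin{enumerate}
\item[(4)] {\bf Coalescence without moments:} The theorems of \cite{BM22} on the direction and coalescence of geodesic rays hold with no assumption on the tail of $\rho$ (Theorem \ref{t:coal}).
\end{enumerate}

\subsection{Outline of the paper}
Section \ref{s:prel} fixes the assumptions and states the tools. In Section \ref{s:loc} we control the length and position of FPP geodesics by routing around clusters of heavy edges. This idea is familiar on $\Z^d$ \cite{CoxD,Kes,AP}, and we implement it with the cycle space argument of Tim\'ar \cite{Tim}. In Section \ref{s:gates} we construct \emph{gates}, which are edges of a word geodesic used by every FPP geodesic travelling along it, and we show that gaps between gates have exponential tails. The underlying pattern, a cheap segment in expensive surroundings, is taken from \cite{Ahl} and \cite[Section 7]{BM22}.

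Gates make $T(x,y)$ a sum of almost local increments, and Section \ref{s:clt} deduces the central limit theorem. No group is involved up to this point. In Section \ref{s:vel} we show that the mean and variance of $T(1,g)$ are H\"older functions of $g$, so that the counting theorems of Cantrell \cite{Can} apply. Section \ref{s:rigid} proves item (3) by adapting a cross-ratio argument used by Gou\"ezel, Math\'eus and Maucourant \cite{GMM} for the Green metric. Section \ref{s:disc} lists some questions, and the appendices contain the postponed proofs.

\section{Preliminaries}\label{s:prel}

Throughout, $\Ga=(V,E)$ is an infinite connected simple graph with degrees at most $\Delta$ and graph distance $d$. Its geodesic triangles are $\delta$-slim, where $\delta\ge1$ is an integer. We call $d$-geodesics \emph{word geodesics} and write $[x,y]$ for any one joining $x$ to $y$. The closed ball $B(o,r)$ is regarded as an induced subgraph. The letters $C,c$ denote positive constants which may change from line to line. Unless otherwise stated, they depend only on $\Ga$, $\rho$ and the moment exponent $p$.

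\subsection{Preliminaries on first passage percolation}\label{s:fpp}
Under $\P$ the weights $\om(e)$, $e\in E$, are independent with law $\rho$. The weight of a path is the sum of the weights of its edges, and $T(x,y)$ is the infimum of the weights of paths from $x$ to $y$. An \emph{$\om$-geodesic} is a self-avoiding path attaining this infimum. An \emph{$\om$-geodesic ray} is a one-sided infinite path whose finite subpaths are $\om$-geodesics.

Let $q_*(\Ga)$ be the supremum of those $q$ for which, in Bernoulli bond percolation with parameter $q$, the expected size of the cluster of a vertex is bounded uniformly over the vertices. Counting paths gives $q_*\ge1/(\Delta-1)$. On a transitive graph, and so on a Cayley graph, $q_*$ is the critical probability \cite{DT}.

\medskip\noindent{\bf Assumptions on $\rho$:} In every statement below we assume that
\begin{enumerate}
\item[i.] $\rho$ is a probability measure on $[0,\infty)$ and is not a point mass;
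\item[ii.] $\rho(\{0\})<q_*(\Ga)$.
\end{enumerate}
Both conditions hold if $\rho$ has no atoms. Moments are assumed only where stated. Let $\sk\le\Delta$ be the least number of edges whose removal disconnects $\Ga$, and let $Z$ be the minimum of $\sk$ independent weights. For $p\ge1$ we consider the condition
\begin{equation}\tag{$M_p$}
\E Z^p<\infty.
\end{equation}
By Lemma \ref{l:Y}, it holds if and only if $\E T(x,y)^p<\infty$ for all $x,y$. It holds whenever $\rho$ has a moment of order $p/\sk$, because $Z^{\sk}$ is at most the product of the $\sk$ weights. For example, if $\Ga$ has no bridge, a finite mean already implies $(M_2)$.

Fix numbers $0\le a_0<a<b$ and $0<\eta<a$ such that
$$\rho([0,a_0])>0,\qquad\rho([b,\infty))>0,\qquad\rho([0,\eta])<q_*.$$
An edge is \emph{small} if its weight is at most $\eta$.

\subsection{Preliminaries on hyperbolic graphs and groups}\label{s:hyp}
Write $\langle x,y\rangle_o=\frac12(d(o,x)+d(o,y)-d(x,y))$. We use two standard facts from \cite[Chapter III.H.1]{BH}; the first is Proposition 1.6 there.
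\begin{enumerate}
\item[(H1)] If a path of length $\ell\ge1$ joins $x$ to $y$, every point of $[x,y]$ is within $\delta\log_2\ell+1$ of that path.
\item[(H2)] We have $\langle x,y\rangle_o\le d(o,[x,y])\le\langle x,y\rangle_o+C$. Consequently, a vertex of $[o,x]$ at distance less than $\langle x,y\rangle_o-\delta$ from $o$ is within $\delta$ of $[o,y]$.
\end{enumerate}
Call a cycle \emph{short} if its length is at most $L:=4\delta+3$. The following well-known fact is proved in Appendix \ref{a:std}.

\begin{lemma}\label{l:cycles}
As an edge set modulo $2$, every closed walk is a sum of short cycles.
\end{lemma}

The rest of this subsection is used only in Sections \ref{s:vel} and \ref{s:rigid}. Let $\Ga$ be the Cayley graph of a non-elementary hyperbolic group $G$ for a finite symmetric generating set. Put $|g|=d(1,g)$, $G_n=\{g:|g|=n\}$ and $\widehat G=G\cup\pG$. Let $\nu$ be a Patterson--Sullivan measure for $d$.
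\begin{enumerate}
\item[(G1)] For $g\in G_n$, the endpoints of word geodesic rays from $1$ through $g$ form a set of $\nu$-measure at most $C/|G_n|$ \cite{Coo}.
\item[(G2)] If $g$ has infinite order, $(g^m)_{m\in\Z}$ is a quasigeodesic with endpoints $g^\pm$, and $g^mx\to g^+$ as $m\to\infty$, uniformly for $x$ in compact subsets of $\widehat G\setminus\{g^-\}$. The pairs $(g^-,g^+)$ are dense in $\pG\times\pG$, and every orbit in $\pG$ is dense \cite[Section 8]{Gro}.
\item[(G3)] There is an integer $N_0\ge1$ such that $\ell(g):=\lim_m|g^m|/m$ lies in $N_0^{-1}\Z$ for all $g$ \cite[Theorem III.$\Gamma$.3.17]{BH}.
\item[(G4)] If $\pG$ is totally disconnected, then $G$ is virtually free \cite[Section 8]{KB}.
\end{enumerate}

A function $\varphi:G\to\R$ is \emph{H\"older} if for each $s\in G$ there are $C_s<\infty$ and $\theta_s\in(0,1)$ such that
$$|\varphi(sg)-\varphi(g)-\varphi(sh)+\varphi(h)|\le C_s\,\theta_s^{\langle g,h\rangle_1}\qquad(g,h\in G).$$

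\begin{theorem}[{Cantrell \cite[Theorems 1.1--1.3 and Section 3]{Can}}]\label{t:cantrell}
Let $\varphi$ be H\"older, Lipschitz for the left and right word metrics, and zero at $1$. Let $g_n$ be uniform on $G_n$. There is $\Lambda\in\R$ such that, for each $\epsilon>0$, the probability that $|\varphi(g_n)-\Lambda n|>\epsilon n$ decays exponentially in $n$. If $\varphi(g)-\Lambda|g|$ is unbounded, then $(\varphi(g_n)-\Lambda n)/\sqrt n$ converges in law to $N(0,\tau^2)$ for some $\tau>0$.
\end{theorem}

\subsection{Probabilistic tools}\label{s:tools}
The first tool is a version of an estimate of Kesten \cite[Proposition 5.8]{Kes}. Its proof is in Appendix \ref{a:std}.

\begin{lemma}\label{l:kesten}
There is $\kappa>0$ with the following property. For all $u\in V$ and $\ell\ge1$, with probability at least $1-Ce^{-c\ell}$, every self-avoiding path of length $\ell$ from $u$ has at least $\kappa\ell$ edges that are not small.
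\end{lemma}

By Borel--Cantelli, almost surely only finitely many self-avoiding paths from any given vertex have weight below any given bound. We always work on this event, which is unaffected by changing finitely many weights. On it, the set of $\om$-geodesics between two vertices is finite and non-empty.

\medskip\noindent{\bf Normal approximation:}
Let $\zeta_1,\dots,\zeta_n$ be independent random elements and let $\zeta'$ be an independent copy of $\zeta$. For $A\subset\{1,\dots,n\}$ and a function $U$ of $\zeta$, let $\E_AU$ be obtained by integrating out the coordinates in $A$, and let $U^A$ be obtained by replacing them with those of $\zeta'$. Put
$$\Pi_AU=U-\E_AU,\qquad\nabla_AU=U-U^A,$$
and write $\Pi_j,\nabla_j$ when $A=\{j\}$. The operators $\Pi_j$ are commuting projections. With $\Phi$ the standard normal distribution function, set
$$\Kol(S)=\sup_{s\in\R}\Big|\P\big(S-\E S\le s\sqrt{\Var S}\big)-\Phi(s)\Big|.$$

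\begin{theorem}\label{t:normal}
Let $2\le p\le3$, $c_0,C_0>0$ and $n\ge2C_0$. Let $S\in L^p$ be a real function of $\zeta_1,\dots,\zeta_n$ such that
\begin{enumerate}
\item[(A)] $\|\Pi_i\Pi_jS\|_p\le C_0e^{-c_0|i-j|}$ for all $i,j$, including $i=j$;
\item[(B)] $\Var\E[S\mid\zeta_j]\ge c_0$ for all but at most $C_0$ indices $j$.
\end{enumerate}
Then $cn\le\Var S\le Cn$, and if $p>2$ then $\Kol(S)\le Cn^{1-p/2}$. Here $c,C$ depend only on $p,c_0,C_0$. If $p=2$, then $\Kol(S)\to0$ along any sequence of such functions with $n\to\infty$ and $c_0,C_0$ fixed, provided that the family of all $(\nabla_jS)^2$ is uniformly integrable.
\end{theorem}

For stationary sequences, the rate $n^{1-p/2}$ under dependence conditions of this kind is due to Jirak \cite{Jir}. There is no stationarity along a general word geodesic, so we prove Theorem \ref{t:normal} in Appendix \ref{a:normal}. The proof combines Tikhomirov's differential equation for the characteristic function \cite{Tik} with resampling differences as in Chatterjee \cite{Cha}.

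\section{Localizing FPP geodesics}\label{s:loc}

The goal of this section is to confine $\om$-geodesics by means of events that do not see how large the large weights are. Call an edge \emph{heavy} if its weight exceeds $M$. Put $K_1=L+2$. The threshold $M>b$, with $\rho([b,M])>0$, and the positive integers $K_2,K_3$ will be chosen in the proof of Theorem \ref{t:loc}.

\begin{defn}
For $o\in V$, an integer $m\ge1$ and $s\in\{1,2\}$, let $\cA_s(o,m)$ be the event that
\begin{enumerate}
\item[(R1)] every connected subgraph which meets $B(o,m)$ and has at most $K_1m$ edges has fewer than $m$ heavy edges;
\item[(R2)] every self-avoiding path of length $K_3m$ starting in $B(o,(K_1+1)m)$ has at least $sK_2m$ edges that are not small.
\end{enumerate}
\end{defn}

Thus $\cA_2\subset\cA_1$. The room between the two events will let us modify the weights in Section \ref{s:gates}.

\begin{theorem}\label{t:loc}
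For suitable $M,K_2,K_3$ there are positive integers $K,K'$ such that the following hold for all $o$ and $m$.
\begin{enumerate}
\item[(a)] The event $\cA_s(o,m)$ is determined by the weights in $B(o,Km)$ and has probability at least $1-Ce^{-m}$.
\item[(b)] On $\cA_1(o,m)$, every $\om$-geodesic with endpoints in $B(o,m)$ lies in $B(o,Km)$ and has at most $Km^2$ edges.
\item[(c)] Let $R\ge2$ be an integer. On $\bigcap_{m\ge R}\cA_1(o,m)$, for all $u,v\in V$, every vertex of $[u,v]\cap B(o,R)$ is within $K'\log R$ of every $\om$-geodesic from $u$ to $v$.
\end{enumerate}
\end{theorem}

We begin with a deterministic lemma, whose proof follows \cite{Tim}. Let $H$ be a finite connected subgraph with $|H|\ge1$ edges. Let $\partial H$ be the set of edges outside $H$ that lie on a short cycle containing an edge of $H$. Then $\partial H$ lies in the $L$-neighborhood of $H$, and $|\partial H|\le\Delta^{L+2}|H|$.

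\begin{lemma}\label{l:bypass}
If two distinct vertices of $H$ are joined by a self-avoiding path $\pi$ with no edge in $H$, then they are joined by a path in $\partial H$.
\end{lemma}

\begin{proof}
Join them by a self-avoiding path $\pi'$ in $H$, and write $\pi+\pi'$ modulo $2$ as a sum of short cycles. Let $O$ be the sum of those cycles in this expression that contain an edge of $H$. The edges of $O$ in $H$ are exactly those of $\pi'$. Hence $O+\pi'\subset\partial H$. The vertices of odd degree in $O+\pi'$ are the two given ones, so they lie in the same component of it.
\end{proof}

Given a set $F$ of edges and an initial subgraph $H_0$, we build an \emph{$F$-hull} as follows. As long as $\partial H_j$ contains an edge of $F$, form $H_{j+1}$ by adding a short cycle containing that edge and an edge of $H_j$. Then $H_j$ is connected and has at most $|H_0|+Lj$ edges, at least $j$ of which are in $F$. If the process stops at $H$, then $\partial H\cap F=\emptyset$.

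\begin{proof}[Proof of Theorem \ref{t:loc}]
(a) A subgraph as in (R1) with at least one edge is the trace of a walk of length $2K_1m$ starting in $B(o,m)$. So (R1) fails with probability at most
$$\Delta^{m+1+2K_1m}\,2^{K_1m}\rho((M,\infty))^m.$$
We fix $M$ so large that this is at most $e^{-m}$ for all $m$. Next fix $K_2$ with $\eta K_2>M\Delta^{L+2}K_1$. If $\kappa K_3\ge2K_2$, then by Lemma \ref{l:kesten}, (R2) fails with probability at most $C\Delta^{(K_1+1)m+1}e^{-cK_3m}$. For large $K_3$ this is at most $Ce^{-m}$. The assertion on dependence holds for any $K\ge K_1+1+K_3$.

(b) Let $\Upsilon$ be an $\om$-geodesic between distinct $u,v\in B(o,m)$. Build a hull of $H_0=[u,v]$ for the set of heavy edges. Since $|H_0|\le2m$, (R1) stops the process in fewer than $m$ steps. The resulting $H$ has at most $K_1m$ edges and lies in $B(o,(K_1+1)m)$, and $\partial H$ has no heavy edge.

Let $\pi$ be a maximal non-trivial subpath of $\Upsilon$ with no edge in $H$. Its endpoints are vertices of $H$. Since $\pi$ is an $\om$-geodesic, Lemma \ref{l:bypass} bounds its weight by $M|\partial H|<\eta K_2m$. By (R2), it has fewer than $K_3m$ edges. There are at most $K_1m+1$ such subpaths, and the remaining edges of $\Upsilon$ are in $H$. This proves (b) for large $K$.

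(c) We adapt the usual proof of the Morse lemma. Let $\Upsilon$ be an $\om$-geodesic from $u$ to $v$, and let $z_0\in[u,v]\cap B(o,R)$. Choose a vertex $z\in[u,v]$ maximizing $d(z,\Upsilon)-\frac14d(z,z_0)$, and put $h=d(z,\Upsilon)$. Then
$$d(z_0,\Upsilon)\le h,\qquad d(z,z_0)\le4h,\qquad d(z',\Upsilon)\le h+\tfrac14d(z,z')\quad(z'\in[u,v]).$$
Assume $h\ge1$. Let $z^\pm$ be the vertices of $[u,v]$ at distance $4h$ on either side of $z$, or the corresponding endpoints if these are closer. Let $w^\pm$ be vertices of $\Upsilon$ nearest to $z^\pm$. Then $d(z^\pm,w^\pm)\le2h$, and $w^\pm=z^\pm$ in the case of an endpoint. In particular $w^\pm\in B(o,R+10h)$.

Follow $[z^-,w^-]$, then $\Upsilon$ to $w^+$, and then $[w^+,z^+]$. This path stays at distance at least $h$ from $z$. By (b) and (H1),
$$h\le\delta\log_2\big(4h+K(R+10h)^2\big)+1,$$
which forces $h\le K'\log R$.
\end{proof}

The same construction identifies the moments of passage times. Let $\cG$ be the $\sigma$-algebra generated by the events $\{\om(e)\le\eta\}$, $\{\om(e)\le a\}$, $\{\om(e)<b\}$ and $\{\om(e)\le M\}$, for $e\in E$. It contains all the events $\cA_s(o,m)$. Put $r_0=1+L\Delta+L$. For an oriented edge $e=(z,z')$, let $Y_e$ be the passage time from $z$ to $z'$ within $B(z,r_0)$.

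\begin{lemma}\label{l:Y}
Condition $(M_p)$ holds if and only if $T(x,y)\in L^p$ for all $x,y$. In that case all the $Y_e$ are stochastically dominated by one variable $Y_*\in L^p$, and
\begin{equation}\label{e:Y}
\|Y_e\mathbf 1_A\|_p\le C\,\P(A)^{1/p}\qquad\text{for all }A\in\cG.
\end{equation}
\end{lemma}

\begin{proof}
If $x,y$ are separated by $\sk$ edges, then $T(x,y)$ is at least the least of their weights. So $(M_p)$ is necessary.

Conversely, let $F$ be a set of fewer than $\sk$ edges, and let $H$ be an $F$-hull of the edge $e$. Then $H\cup\partial H\subset B(z,r_0)$. Some self-avoiding path from $z$ to $z'$ avoids $F$. Replace its maximal subpaths with no edge in $H$ by paths in $\partial H$. This shows that $F$ does not separate $z$ from $z'$ in $B(z,r_0)$. By Menger's theorem, this ball contains $\sk$ edge-disjoint paths from $z$ to $z'$, each of length at most $\ell_0=\Delta^{r_0+1}$. Therefore
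$$\P(Y_e>t)\le\big(\ell_0\,\rho((t/\ell_0,\infty))\big)^{\sk}=\ell_0^{\sk}\,\P(\ell_0Z>t).$$
This provides $Y_*$, and $T(x,y)\in L^p$ follows from the triangle inequality.

Given $\cG$, the weights are independent and have uniformly bounded densities with respect to $\rho$. As $Y_e$ depends on a bounded number of them, $\E[Y_e^p\mid\cG]\le C$. This gives \eqref{e:Y}.
\end{proof}

\section{Gates and coalescence}\label{s:gates}

In this section we construct gates and use them to prove the following theorem. No moment is assumed.

\begin{theorem}\label{t:coal}
Almost surely every $\om$-geodesic ray converges to a point of $\partial\Ga$. For each fixed $\xi\in\partial\Ga$, almost surely every vertex is the origin of an $\om$-geodesic ray converging to $\xi$, and any two $\om$-geodesic rays converging to $\xi$ share infinitely many edges. If $\rho$ has no atoms, they coincide from any common vertex onwards; in particular the ray from each vertex is unique.
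\end{theorem}

\subsection{Gates and their properties}
Fix an integer $D\ge3\delta$ so large that, with $r=K'\log(2D)+3\delta$,
\begin{equation}\label{e:D}
(b-a)(D-2r)>4rM,\qquad\sup_o\sum_{m\ge2D}\P(\cA_2(o,m)^c)\le\tfrac12.
\end{equation}
Let $(x_i)$ be a word geodesic, finite or infinite, and put $e_k=\{x_{k-1},x_k\}$. Call the index $k$ \emph{interior} if $x_{k-D}$ and $x_{k+D}$ are defined, and let $I_k$ be the segment of the geodesic between them.

\begin{defn}
For interior $k$, let $\cP_k$ be the event that the edges of $I_k$ have weight at most $a$, and all other edges of $B(x_k,6D)$ have weight in $[b,M]$. We call $e_k$ a {\bf gate} on the event
$$\cB_k=\cP_k\cap\bigcap_{m\ge2D}\cA_1(x_k,m).$$
\end{defn}

Note that $\cB_k\in\cG$. The constants in the next proposition do not depend on the word geodesic.

\begin{prop}\label{p:gates}
\leavevmode
\begin{enumerate}
\item[(a)] On $\cB_k$, whenever $[u,v]$ passes within $3\delta$ of both $x_{k-D}$ and $x_{k+D}$, every $\om$-geodesic from $u$ to $v$ contains $e_k$.
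\item[(b)] There is $\beta>0$ such that $\P(\cB_k)\ge\beta$ for every interior $k$.
\item[(c)] If $J$ is a set of $n$ consecutive interior indices, then $\P(\bigcap_{k\in J}\cB_k^c)\le Ce^{-cn}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By Theorem \ref{t:loc}(c) with $o=x_k$ and $R=2D$, such an $\om$-geodesic $\Upsilon$ has vertices $w^\pm$ within $r$ of $x_{k\pm D}$. Put
$$W^-=\{w^-,x_{k-D},\dots,x_{k-1}\},\qquad W^+=\{x_k,\dots,x_{k+D},w^+\}.$$
Since $d(w^\pm,W^\mp)\ge D-2r>0$, these sets are disjoint. Take a subpath $\pi$ of $\Upsilon$ joining some $s\in W^-$ to some $t\in W^+$, with no other vertex in $W^-\cup W^+$.

Suppose $e_k\notin\Upsilon$. Every other edge of $I_k$ has both ends in $W^-$ or both in $W^+$, so $\pi$ uses no edge of $I_k$. Its first $d(s,t)\le2D+2r$ edges lie in $B(x_k,6D)$. Hence $T(s,t)\ge b\,d(s,t)$.

If $s\ne w^-$ and $t\ne w^+$, then travelling along $I_k$ gives $T(s,t)\le a\,d(s,t)$, a contradiction. Otherwise $d(s,t)\ge D-2r$. Using $I_k$, and the segments $[w^\pm,x_{k\pm D}]$ where needed, we get from \eqref{e:D}
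$$T(s,t)\le2rM+a\big(d(s,t)+2r\big)\le a\,d(s,t)+4rM<b\,d(s,t).$$
This is again a contradiction.

(b) The event $\cP_k$ constrains a bounded number of weights, so its probability is bounded below. Form $\om^*$ from $\om$ by replacing the weights in $B(x_k,6D)$ with an independent sample conditioned on $\cP_k$. Then $\om^*$ has law $\P(\cdot\mid\cP_k)$. The replacement creates no heavy edge and at most $2D$ small edges. So for $m\ge2D$, $\om\in\cA_2(x_k,m)$ implies $\om^*\in\cA_1(x_k,m)$. By \eqref{e:D}, $\P(\cB_k\mid\cP_k)\ge\frac12$.

(c) Let $m_0\ge6D$ be a large integer. Define $\cB_k'$ like $\cB_k$, but using only $2D\le m\le m_0$. This event has probability at least $\beta$ and is determined by $B(x_k,Km_0)$. So the events $\cB'_k$ are independent along each residue class modulo $2Km_0+1$. By Hoeffding's inequality, at least $\beta n/2$ of those with $k\in J$ occur, outside an event whose probability is exponentially small in $n$ for fixed $m_0$.

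Suppose that this many occur and that no $\cB_k$ with $k\in J$ does. For each $k$ where $\cB_k'$ occurs, there is $m_k>m_0$ for which $\cA_1(x_k,m_k)$ fails. From the intervals $[k-Km_k,k+Km_k]$ select a disjoint subfamily greedily, in order of decreasing length. The threefold dilates of the selected intervals cover all these $k$. So the selected indices satisfy $\sum m_k\ge\theta n$, where $\theta=\beta/(14K)$.

For any deterministic family of disjoint intervals, the balls $B(x_k,Km_k)$ are disjoint, and the corresponding failures are independent. Each has probability at most $e^{-2m_k/3}$ if $m_0$ is large. A union bound over all families with $\sum m_k\ge\theta n$ gives
$$e^{-\theta n/3}\Big(1+\sum_{m>m_0}e^{-m/3}\Big)^n.$$
Since $\theta$ does not depend on $m_0$, this is at most $e^{-\theta n/6}$ for large $m_0$.
\end{proof}

\subsection{Coalescence of $\om$-geodesic rays}

\begin{proof}[Proof of Theorem \ref{t:coal}]
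For the first assertion we argue as in \cite[Theorem 6.6]{BM22}. Fix $o\in V$. Almost surely $\cA_1(o,m)$ holds for all large $m$. If an $\om$-geodesic ray $(u_j)$ does not converge to a boundary point, then by (H2) there are arbitrarily large $j<j'$ for which $[u_j,u_{j'}]$ meets a fixed ball about $o$. By Theorem \ref{t:loc}(c), the ray visits a larger fixed ball infinitely often. This is impossible for a self-avoiding path.

Now fix a word geodesic ray $(x_i)$ converging to $\xi$. By Proposition \ref{p:gates}(c), it almost surely has infinitely many gates. Let $u\in V$ and $v_j\to\xi$. For fixed $i>d(x_0,u)+2\delta$ and large $j$, the vertex $x_i$ is within $\delta$ of $[x_0,v_j]$ by (H2), and hence within $2\delta$ of $[u,v_j]$. So each gate $e_k$ with $k>d(x_0,u)+2\delta+D$ lies on all $\om$-geodesics from $u$ to $v_j$ once $j$ is large. In particular, every $\om$-geodesic ray converging to $\xi$ contains all but finitely many gates.

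For existence, take a subsequential limit of $\om$-geodesics from $u$ to $x_j$. It contains each of these gates $e_k$, because there are only finitely many $\om$-geodesics from $u$ to $x_k$. By the first assertion it converges to $\xi$. Finally, if $\rho$ has no atoms, $\om$-geodesics between vertices are almost surely unique. Two rays with infinitely many common vertices then agree after any one of them.
\end{proof}

\section{Central limit theorem along word geodesics}\label{s:clt}

We can now prove the main result of the paper.

\begin{theorem}\label{t:clt}
Assume $(M_2)$. Then $c\,d(x,y)\le\Var T(x,y)\le C\,d(x,y)$ for all $x,y\in V$, and
$$\lim_{n\to\infty}\ \sup_{d(x,y)=n}\Kol\big(T(x,y)\big)=0.$$
If $(M_p)$ holds for some $p\in(2,3]$, then for all $x\ne y$,
$$\Kol\big(T(x,y)\big)\le C\,d(x,y)^{1-p/2}.$$
\end{theorem}

For an oriented edge $e=(z,z')$ and $y\in V$, define the increment
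$$\Theta_e(y)=T(z,y)-T(z',y).$$
It satisfies $|\Theta_e(y)|\le Y_e$. We first show that it depends very little on what happens far from $z$. Because of \eqref{e:Y}, no integrability is lost in this step.

\begin{prop}\label{p:incr}
Assume $(M_p)$ for some $p\ge1$. For all $e=(z,z')$ and $y,y'\in V$:
\begin{enumerate}
\item[(a)] $\|\Theta_e(y)-\Theta_e(y')\|_p\le Ce^{-c\langle y,y'\rangle_z}$;
\item[(b)] for every $R\ge0$, the variable $\Theta_e(y)$ is within $Ce^{-cR}$ in $L^p$ of a function of the weights in $B(z,R)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $N=\langle y,y'\rangle_z$ and $[z,y]=(x_0,x_1,\dots)$. If $i<N-\delta$, then $x_i$ is within $\delta$ of $[z,y']$ by (H2). It is therefore within $2\delta+1\le3\delta$ of each of $[z,y]$, $[z',y]$, $[z,y']$ and $[z',y']$. Suppose that some $e_k$ with $D\le k<N-\delta-D$ is a gate. By Proposition \ref{p:gates}(a), the $\om$-geodesics for all four pairs pass through $x_k$, so
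$$\Theta_e(y)=T(z,x_k)-T(z',x_k)=\Theta_e(y').$$
The event that there is no such gate belongs to $\cG$ and has probability at most $Ce^{-cN}$. On it the difference is at most $2Y_e$. Now apply \eqref{e:Y}.

(b) We may assume $R\ge\max(r_0,K)$. Put $m=\lfloor R/K\rfloor$, and let $y'$ be the vertex of $[z,y]$ at distance $\min(m,d(z,y))$ from $z$. Either $y'=y$ or $\langle y,y'\rangle_z=m$, so by (a) it suffices to approximate $\Theta_e(y')$. Compute this increment using only paths in $B(z,R)$. The result is bounded in absolute value by $Y_e$, and it equals $\Theta_e(y')$ on $\cA_1(z,m)$ by Theorem \ref{t:loc}(b). Apply \eqref{e:Y} again.
\end{proof}

For the lower bound on the variance we use the influence of single edges, as Newman and Piza do in \cite{NP}.

\begin{lemma}\label{l:infl}
Assume $(M_2)$. If $(x_0,\dots,x_n)$ is a word geodesic and $D\le k\le n-D$, then $\Var\E[T(x_0,x_n)\mid\om(e_k)]\ge c$.
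\end{lemma}

\begin{proof}
Let $\om^s$ be $\om$ with the weight of $e_k$ set to $s$. Let $f(s)$ be the expectation of $T(x_0,x_n)$ computed in $\om^s$. Then $f$ is non-decreasing, and the conditional expectation in the statement is $f(\om(e_k))$.

If $\om\in\cB_k$, then $\om^a\in\cB_k$, because $\eta<a<M$. In that case the $\om^a$-geodesics from $x_0$ to $x_n$ use $e_k$. Lowering its weight to $a_0$ then lowers the passage time by at least $a-a_0$. Hence $f(a)-f(a_0)\ge\beta(a-a_0)$, and
$$\Var f(\om(e_k))\ge\rho([0,a_0])\,\rho([a,\infty))\,\beta^2(a-a_0)^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:clt}]
Write $[x,y]=(x_0,\dots,x_n)$ and $S=T(x,y)$. Partition the edges by their distance from $x$:
$$E_j=\{e:d(x,e)=j-1\}\quad(1\le j<n),\qquad E_n=\{e:d(x,e)\ge n-1\}.$$
Let $\zeta_j$ be the collection of weights in $E_j$. We check the hypotheses of Theorem \ref{t:normal}. Since $e_k\in E_k$, Lemma \ref{l:infl} gives (B).

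We have $S=\sum_{l=1}^n\Theta_l$, where $\Theta_l=\Theta_{(x_l,x_{l-1})}(x)$. The ball $B(x_l,R)$ contains edges of $E_j$ only if $|j-l|\le R+1$. So Proposition \ref{p:incr}(b) gives $\|\Pi_j\Theta_l\|_p\le Ce^{-c|j-l|}$. The operators $\Pi_i,\Pi_j$ commute and have norm at most $2$, and hence
$$\|\Pi_i\Pi_jS\|_p\le C\sum_le^{-c\max(|i-l|,|j-l|)}\le Ce^{-c|i-j|/2}.$$
This is (A).

For every integer $R$, the variable $\nabla_jS$ is within $Ce^{-cR}$ in $L^2$ of $\sum_{|l-j|\le R}\nabla_j\Theta_l$. The absolute value of this sum is bounded by a sum of $4R+2$ variables, each stochastically dominated by $Y_*\in L^2$. Therefore the variables $(\nabla_jS)^2$ are uniformly integrable over all $x,y,j$.

Theorem \ref{t:normal} now gives all the assertions for $n$ larger than a constant. For bounded $n\ge1$, only the lower bound on the variance needs comment. We have $S\le an$ if all weights on $[x,y]$ are at most $a$, and $S\ge bn$ if all weights in $B(x,n)$ are at least $b$. Both events have probability bounded below.
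\end{proof}

\section{Velocity and limiting variance}\label{s:vel}

In this section and the next, $\Ga$ is a Cayley graph of a non-elementary hyperbolic group $G$. Write
$$\mu(x,y)=\E T(x,y),\qquad\sV(x,y)=\Var T(x,y).$$
Both functions are symmetric and $G$-invariant. Under $(M_1)$, Lemmas \ref{l:kesten} and \ref{l:Y} give
\begin{equation}\label{e:qi}
c\,d(x,y)-C\le\mu(x,y)\le C\,d(x,y).
\end{equation}

\begin{theorem}\label{t:vel}
Assume $(M_1)$. There is $v\in(0,\infty)$ such that, for $\nu$-almost every $\xi$ and every word geodesic ray $(x_n)$ from $1$ to $\xi$,
$$T(1,x_n)/n\to v\quad\text{almost surely and in }L^1.$$
Under $(M_2)$ there is $\sigma\in(0,\infty)$ such that, for $\nu$-almost every $\xi$ and every such ray,
$$\frac{\sV(1,x_n)}n\to\sigma^2,\qquad\frac{T(1,x_n)-\mu(1,x_n)}{\sqrt n}\Rightarrow N(0,\sigma^2).$$
\end{theorem}

The proof uses two lemmas. The first concerns the deterministic functions $\mu$ and $\sV$.

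\begin{lemma}\label{l:holder}
The function $\mu(1,\cdot)$ under $(M_1)$, and the function $\sV(1,\cdot)$ under $(M_2)$, satisfy the hypotheses of Theorem \ref{t:cantrell}.
\end{lemma}

\begin{proof}
Let $f$ be $\mu$ or $\sV$, and put $\varphi=f(1,\cdot)$. Then $\varphi(g^{-1})=\varphi(g)$ and $\varphi(sg)=f(s^{-1},g)$. By summing along $[1,s^{-1}]$, it suffices to prove the following for each edge $e=(z,z')$: the difference $f(z,y)-f(z',y)$ is bounded by a constant, and it changes by at most $Ce^{-cN}$ when $y$ is replaced by $y'$, where $N=\langle y,y'\rangle_z$. For $\mu$ this follows from $|\Theta_e|\le Y_e$ and Proposition \ref{p:incr}(a).

For $\sV$, let $(z_j)$ be any path from $z$ to $y$. Then
\begin{equation}\label{e:var}
\sV(z,y)-\sV(z',y)=2\sum_j\Cov\big(\Theta_e(y),\Theta_{(z_j,z_{j+1})}(y)\big)-\Var\Theta_e(y).
\end{equation}
If $d(z,z_j)\ge j-2\delta$, then Proposition \ref{p:incr}(b), applied in two disjoint balls, bounds the $j$th covariance by $Ce^{-cj}$. Taking the path $[z,y]$ proves boundedness. We may now assume $N>2\delta$.

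Put $m=\lfloor N/2\rfloor$. For $y$ use the path $[z,y]$. For $y'$ follow its first $m$ edges, cross to $[z,y']$ in at most $\delta$ steps using (H2), and continue along $[z,y']$. Both paths satisfy $d(z,z_j)\ge j-2\delta$, so in both cases the terms with $j\ge m$ contribute $O(e^{-cN})$ to \eqref{e:var}. For $j<m$ the edges are the same, and $\langle y,y'\rangle_{z_j}\ge N/2$. By Proposition \ref{p:incr}(a), each of these $m$ covariances changes by $O(e^{-cN})$, and so does $\Var\Theta_e$. Summing, and decreasing $c$, completes the proof.
\end{proof}

The second lemma holds in every direction.

\begin{lemma}\label{l:slln}
Assume $(M_1)$. For every word geodesic ray $(x_n)$, we have $(T(x_0,x_n)-\mu(x_0,x_n))/n\to0$ almost surely and in $L^1$.
\end{lemma}

\begin{proof}
Write $T(x_0,x_n)=\sum_{l\le n}\Theta_l$ as in the proof of Theorem \ref{t:clt}, and put $Y_l=Y_{(x_l,x_{l-1})}$. Let $\widehat\Theta_l=\max(-A,\min(A,\Theta_l))$. Proposition \ref{p:incr}(b) with $p=1$ gives $|\Cov(\widehat\Theta_j,\widehat\Theta_l)|\le CAe^{-c|j-l|}$. So the centered averages of the $\widehat\Theta_l$ have variance $O(1/n)$. They tend to $0$ almost surely along the squares, and hence along all $n$, since the terms are bounded.

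We also have $|\Theta_l-\widehat\Theta_l|\le(Y_l-A)_+$. Along each residue class modulo $2r_0+1$, the $Y_l$ are independent and can be coupled below i.i.d.\ copies of $Y_*$. So the averages of $(Y_l-A)_+$ have expectation, and almost sure upper limit, at most $\E(Y_*-A)_+$. Let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vel}]
Let $v$ and $\sigma^2$ be the constants $\Lambda$ that Theorem \ref{t:cantrell} assigns to $\mu(1,\cdot)$ and $\sV(1,\cdot)$. They are positive by \eqref{e:qi} and Theorem \ref{t:clt}. Let $\varphi$ be either function, and let $\epsilon>0$. By Theorem \ref{t:cantrell} and (G1), the endpoints of rays with $|\varphi(x_n)-\Lambda n|>\epsilon n$ form a set of exponentially small $\nu$-measure. By Borel--Cantelli, $\varphi(x_n)/n\to\Lambda$ along every ray to $\nu$-almost every $\xi$. Lemma \ref{l:slln} and Theorem \ref{t:clt} give the remaining assertions.
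\end{proof}

\section{Directions without a velocity}\label{s:rigid}

Assume $(M_1)$. As in \cite{BM22}, the velocity in the direction $\xi$ is $v(\xi)=\lim_n\mu(1,x_n)/n$, taken along a word geodesic ray to $\xi$, when the limit exists. By the triangle inequality and \eqref{e:qi}, its existence and value do not depend on the ray and are $G$-invariant. For $g$ of infinite order put $\ell_\mu(g)=\lim_m\mu(1,g^m)/m$. The sequence $(g^m)_{m\ge0}$ is at finite Hausdorff distance from a ray to $g^+$, so
$$v(g^+)=\ell_\mu(g)/\ell(g)>0.$$

\begin{theorem}\label{t:rigid}
Assume $(M_1)$, and suppose that $G$ is not virtually free.
\begin{enumerate}
\item[(a)] There are elements $g,h$ of infinite order with $v(g^+)\ne v(h^+)$.
\item[(b)] The set of $\xi$ for which $v(\xi)$ does not exist is residual in $\pG$.
\item[(c)] Let $g_n$ be uniform on $G_n$ and independent of the weights. There is $\tau>0$ such that $(\mu(1,g_n)-vn)/\sqrt n\Rightarrow N(0,\tau^2)$. Under $(M_2)$,
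$$\frac{T(1,g_n)-vn}{\sqrt n}\Rightarrow N(0,\sigma^2+\tau^2).$$
\end{enumerate}
\end{theorem}

The reason is that averaging over the weights makes the Gromov product continuous at infinity, whereas the word metric has discrete translation lengths. Put
$$(x|y)=\tfrac12\big(\mu(1,x)+\mu(1,y)-\mu(x,y)\big),$$
and abbreviate $\langle x,y\rangle_1$ to $\langle x,y\rangle$.

\begin{lemma}\label{l:product}
The function $(\cdot|\cdot)$ extends continuously to the complement of $\{(\xi,\xi):\xi\in\pG\}$ in $\widehat G\times\widehat G$. Moreover $(x|y)\ge c\langle x,y\rangle-C$ for $x,y\in G$.
\end{lemma}

\begin{proof}
Orient $[1,x]$ towards $x$. Then $2(x|y)=\mu(1,x)+\sum_{e\in[1,x]}\E\Theta_e(y)$. For $z\in[1,x]$ we have $\langle z,y\rangle\le\langle x,y\rangle$, and so
$$\langle y,y'\rangle_z=|z|+\langle y,y'\rangle-\langle z,y\rangle-\langle z,y'\rangle\ge|z|+\langle y,y'\rangle-\langle x,y\rangle-\langle x,y'\rangle.$$
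Summing Proposition \ref{p:incr}(a) along $[1,x]$ gives
$$|(x|y)-(x|y')|\le C\exp\big(-c(\langle y,y'\rangle-\langle x,y\rangle-\langle x,y'\rangle)\big).$$
The same holds with the two variables exchanged. Near any pair off the boundary diagonal, $\langle x,y\rangle$ is bounded. The continuous extension follows from the Cauchy criterion.

If $w\in[x,y]$, then
$$\mu(x,y)-\mu(w,y)-\mu(x,w)=\sum_{e\in[x,w]}\E\big[\Theta_e(y)-\Theta_e(w)\big].$$
Since $\langle y,w\rangle_z=d(z,w)$ for $z\in[x,w]$, this sum is $O(1)$ by Proposition \ref{p:incr}(a). Now take a vertex $w$ within $\delta+1$ of all three sides of a triangle with vertices $1,x,y$. Applying the last estimate to each side gives $(x|y)=\mu(1,w)+O(1)$. Also $\langle x,y\rangle=|w|+O(1)$, and \eqref{e:qi} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
(a) Suppose that all the $v(g^+)$ have the same value $v_0$. By (G3), $\frac12\ell_\mu(g)$ lies in $\mathbb L=\frac{v_0}{2N_0}\Z$ for every $g$ of infinite order. We recover cross-ratios from translation lengths by Otal's method \cite{Ota}, and then conclude as in \cite{GMM}.

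We have $\mu(1,g^{m+1})-\mu(1,g^m)=\mu(1,g)-2(g^{-1}|g^m)$. Letting $m\to\infty$ gives
\begin{equation}\label{e:length}
\ell_\mu(g)=\mu(1,g)-2(g^{-1}|g^+).
\end{equation}
Let $g,h$ have infinite order and four distinct fixed points, and put $k_n=g^nh^n$. By (G2), for large $n$ the element $k_n$ maps the complement of any given neighborhood of $h^-$ into any given neighborhood of $g^+$. So $k_n$ has infinite order for large $n$, and $k_n^+\to g^+$. Likewise $k_n^{-1}=h^{-n}g^{-n}\to h^-$. Also
$$\mu(1,k_n)=\mu(1,g^n)+\mu(1,h^n)-2(g^{-n}|h^n).$$
Apply \eqref{e:length} to $g^n$, $h^n$ and $k_n$. By Lemma \ref{l:product},
$$\tfrac12\big(\ell_\mu(g^n)+\ell_\mu(h^n)-\ell_\mu(k_n)\big)\to(g^-|h^+)-(h^-|h^+)-(g^-|g^+)+(h^-|g^+).$$
The limit therefore belongs to $\mathbb L$.

Fix distinct $\alpha,\alpha'\in\pG$, and put $f(\xi)=(\alpha|\xi)-(\alpha'|\xi)$ on $\pG\setminus\{\alpha,\alpha'\}$. By continuity and the density of fixed point pairs, $f(\xi)-f(\xi')\in\mathbb L$ for all $\xi,\xi'$ in this set. Hence $f$ omits some real value $s$. By Lemma \ref{l:product}, $f$ is continuous and tends to $+\infty$ at $\alpha$ and to $-\infty$ at $\alpha'$. Thus $\{\alpha\}\cup\{f>s\}$ and $\{\alpha'\}\cup\{f<s\}$ are complementary open sets. It follows that $\pG$ is totally disconnected. By (G4), $G$ is virtually free, a contradiction.

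(b) Choose $g,h$ and $s_1,s_2$ with $v(g^+)<s_1<s_2<v(h^+)$. For each $\xi$ choose a ray $(x_n)$ from $1$ to $\xi$, and put $f_n(\xi)=\mu(1,x_n)/n$. By (H2), for fixed $\xi$ and $n$ we have $|f_n(\xi')-f_n(\xi)|\le C/n$ for all $\xi'$ near $\xi$. So for every $N$, the set $\bigcup_{n\ge N}\{f_n<s_1\}$ contains an open neighborhood of the dense orbit $Gg^+$. Similarly $\bigcup_{n\ge N}\{f_n>s_2\}$ contains an open neighborhood of $Gh^+$. The intersection of all these sets is residual, and $f_n$ does not converge on it.

(c) By (a), the function $\mu(1,g)-v|g|$ is unbounded. The first assertion then follows from Lemma \ref{l:holder} and Theorem \ref{t:cantrell}. Under $(M_2)$, the same results give $\sV(1,g_n)/n\to\sigma^2$ in probability. Theorem \ref{t:clt} is uniform in the endpoints. So the conditional law of $(T(1,g_n)-\mu(1,g_n))/\sqrt n$ given $g_n$ converges in probability to $N(0,\sigma^2)$. This variable and $(\mu(1,g_n)-vn)/\sqrt n$ therefore converge jointly to independent Gaussians, and we add them.
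\end{proof}

\section{Discussion and future directions}\label{s:disc}

The moment condition in Theorem \ref{t:clt} is necessary, but the condition on the atom at $0$ is not: on a tree, any non-degenerate law with finite variance gives Gaussian fluctuations.

\begin{qn}
{\rm On a hyperbolic Cayley graph, does Theorem \ref{t:clt} hold whenever $\rho(\{0\})$ is below the uniqueness threshold of Bernoulli percolation?}
\end{qn}

Theorem \ref{t:rigid} reduces \cite[Question 9.2]{BM22} to virtually free groups. For these the answer depends on the generating set, by the examples in \cite[Section 5.3]{BM22}, and we have not classified the possibilities.

\begin{qn}
{\rm For which Cayley graphs of virtually free groups does the velocity exist in every direction?}
\end{qn}

\appendix

\section{Proofs of the preliminary lemmas}\label{a:std}

\begin{proof}[Proof of Lemma \ref{l:cycles}]
A closed walk is a sum of cycles no longer than itself. By induction, it suffices to split a cycle of length $\ell>L$ into shorter closed walks. If two of its vertices are closer in $\Ga$ than along the cycle, a word geodesic between them does this. Otherwise the cycle is a geodesic triangle with sides of lengths $\lfloor\ell/2\rfloor$, $\lfloor\ell/2\rfloor$ and at most $1$. A middle vertex of the first side is then at distance $\lfloor\ell/4\rfloor>\delta$ from the other two, which is impossible.
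\end{proof}

\begin{proof}[Proof of Lemma \ref{l:kesten}]
Write $w\leftrightarrow w'$ if a path of small edges joins $w$ to $w'$. By the choice of $\eta$, the number $\chi=\sup_w\sum_{w'}\P(w\leftrightarrow w')$ is finite. So each $w$ has an integer radius $1\le r(w)\le\lceil4\chi\rceil$ with
$$\sum_{w':\,d(w,w')=r(w)}\P(w\leftrightarrow w')\le\tfrac14.$$
Let $N$ bound the number of vertices in a ball of radius $\lceil4\chi\rceil$. On a self-avoiding path of length $\ell\ge N$ from $u_0=u$, let $u_{j+1}$ be the first vertex after $u_j$ at distance $r(u_j)$ from $u_j$. This defines at least $k=\lfloor\ell/N\rfloor$ edge-disjoint pieces.

Suppose that at most $\theta k$ of the first $k$ pieces contain an edge that is not small. The others witness disjoint connections $u_j\leftrightarrow u_{j+1}$. Apply the BK inequality \cite{BK}, and sum over the set of exceptional pieces and over $u_k,\dots,u_1$. The probability that such a path exists is at most $2^kN^{\theta k}4^{-(1-\theta)k}$. For small $\theta>0$ this is at most $(3/4)^k$. Take $\kappa=\theta/(2N)$.
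\end{proof}

\section{Proof of the normal approximation theorem}\label{a:normal}

In this appendix constants depend only on $p,c_0,C_0$. We may assume $\E S=0$. For $q\ge1$, any function $U$ of $\zeta$, and disjoint sets $A,B$, Jensen's inequality and telescoping give
\begin{gather*}
\|\Pi_AU\|_q\le\|\nabla_AU\|_q\le2\|\Pi_AU\|_q,\qquad\|\Pi_AU\|_q\le\sum_{i\in A}\|\Pi_iU\|_q,\\
\|\nabla_A\nabla_BU\|_q\le4\|\Pi_A\Pi_BU\|_q.
\end{gather*}
So by (A), if $J$ is an interval and $B$ is at distance at least $m\ge1$ from it,
\begin{equation}\label{e:far}
\|\Pi_J\Pi_BS\|_p\le Ce^{-cm}.
\end{equation}
Moreover, for an interval $J$ with $|J|\ge2C_0$,
\begin{equation}\label{e:size}
c|J|\le\|\Pi_JS\|_2^2\le\|\Pi_JS\|_p^2\le C|J|.
\end{equation}
Indeed, the variables $\E[S\mid\zeta_j]$, $j\in J$, are the projections of $\Pi_JS$ onto mutually orthogonal subspaces, so (B) gives the lower bound. The upper bound follows from Burkholder's inequality for the martingale sum $\Pi_JS=\sum_{j\in J}\E_{J\cap(j,n]}\Pi_jS$. In particular $s^2:=\Var S$ is comparable to $n$.

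For $0<t\le1$ put $F=e^{\ii tS}$, $\phi(t)=\E F$, and
$$\psi(A)=\E|\E_AF|^2=\E e^{\ii t\nabla_AS}.$$
Then $0\le\psi\le1$, and $\psi(A)$ decreases as $A$ grows.

\begin{lemma}\label{l:decay}
Let $p>2$. There is $t_0\in(0,1]$ such that $\psi(J)\le Ce^{-ct\sqrt{|J|}}$ for all $0<t\le t_0$ and all intervals $J$.
\end{lemma}

\begin{proof}
For $m\le n$, let $\psi_m$ be the maximum of $\psi$ over intervals of length $m$. Let $J$ have length $3m$ and outer thirds $J_1,J_2$. Cut $\{1,\dots,n\}$ at the middle of $J$ into $A_1\supset J_1$ and $A_2\supset J_2$. The variables $\nabla_{J_1}\E_{A_2}S$ and $\nabla_{J_2}\E_{A_1}S$ are independent. By \eqref{e:far}, they are within $Ce^{-cm}$ in $L^1$ of $\nabla_{J_1}S$ and $\nabla_{J_2}S$ respectively. The same bound applies to the last term of
$$\nabla_{J_1\cup J_2}S=\nabla_{J_1}S+\nabla_{J_2}S-\nabla_{J_1}\nabla_{J_2}S.$$
Since $\psi(J)\le\psi(J_1\cup J_2)$, we obtain $\psi_{3m}\le\psi_m^2+Ce^{-3c_1m}$ for some $c_1>0$. Hence $y_m=\psi_m+e^{-c_1m}$ satisfies $y_{3m}\le y_m^2$ once $m$ exceeds a constant.

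The inequality $\cos x\le1-x^2/2+|x|^p$ and \eqref{e:size} give
$$\psi_m\le1-ct^2m+C(t^2m)^{p/2}\qquad(2C_0\le m\le n).$$
Put $m_0=\lceil\epsilon/t^2\rceil$. The lemma is trivial for $|J|<m_0$, so assume $m_0\le|J|$. Choosing first $\epsilon$ and then $t_0$ small makes $m_0$ as large as required and gives $y_{m_0}\le1-c_2$, with $c_2>0$ a constant. If $3^jm_0\le|J|<3^{j+1}m_0$, it follows that $\psi(J)\le(1-c_2)^{2^j}$. Finally, $2^{j+1}\ge\sqrt{|J|/m_0}\ge ct\sqrt{|J|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:normal}]
The variance bounds were proved above, and we may assume that $n$ is large.

\medskip\noindent{\bf An identity for $\phi'$:}
Let $\sM_j=\E_{(j,n]}\Pi_j$, so that $U-\E U=\sum_j\sM_jU$. Put
$$Q_j=\overline F\,\Pi_jF=\E\big[1-e^{-\ii t\nabla_jS}\,\big|\,\zeta\big].$$
Since $\E_j\sM_j=0$, we have $\E[(\sM_jU)F]=\E[(\sM_jU)Q_jF]$. Apply this first to $U=S$ and then to $U=V_j$, where
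$$V_j=(\sM_jS)Q_j,\qquad W_{jl}=(\sM_lV_j)Q_l.$$
We obtain
\begin{equation}\label{e:ode}
\phi'(t)=\ii\,\E[SF]=\ii\,\phi(t)\sum_j\E V_j+\ii\sum_{j,l}\E[W_{jl}F].
\end{equation}
Now $\sum_j\E[(\sM_jS)\nabla_jS]=s^2$ and $|1-e^{-\ii x}-\ii x|\le2\min(|x|,x^2)\le2|x|^{p-1}$. By H\"older's inequality,
\begin{equation}\label{e:main}
\Big|\sum_j\E V_j-\ii ts^2\Big|\le2\sum_j\E\big[|\sM_jS|\min(|t\nabla_jS|,|t\nabla_jS|^2)\big]\le Cnt^{p-1}.
\end{equation}

\medskip\noindent{\bf Bounds on $W_{jl}$:}
Say that $U$ has \emph{size $\alpha$ at $j$ in $L^q$} if $\|U\|_q\le C\alpha$ and $\|\Pi_iU\|_q\le C\alpha e^{-c|i-j|}$ for all $i$. This property is preserved by each $\sM_l$. By (A), $\sM_jS$ has size $1$ at $j$ in $L^p$. Also $Q_j$ has size $t$ at $j$ in $L^p$, because $\|Q_j\|_p\le t\|\nabla_jS\|_p$ and $\|\nabla_iQ_j\|_p\le t\|\nabla_i\nabla_jS\|_p$ for $i\ne j$.

Put $q=2p/(p-1)\ge p$ and $\alpha=t^{p/q}=t^{(p-1)/2}$. The conjugate exponent $q'$ satisfies $1/q'=1/p+1/q$. Since $|Q_j|\le2$, interpolation shows that $Q_j$ has size $\alpha$ at $j$ in $L^q$. The product rule
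$$\nabla_i(UU')=(\nabla_iU)U'+U^{\{i\}}\nabla_iU'$$
and H\"older's inequality show that $V_j$ has size $\alpha$ at $j$ in $L^{q'}$. In particular $\|\sM_lV_j\|_{q'}\le C\alpha e^{-c|j-l|}$. A second application gives
\begin{gather}
\|W_{jl}\|_1\le C\alpha\|Q_l\|_q\,e^{-c|j-l|}\le Ct^{p-1}e^{-c|j-l|},\label{e:W1}\\
\|\Pi_iW_{jl}\|_1\le Ct^{p-1}\big(e^{-c|i-j|}+e^{-c|i-l|}\big).\label{e:W2}
\end{gather}
We also have $\|W_{jl}\|_2\le4\|\sM_jS\|_2\le C$.

\medskip\noindent{\bf The case $p>2$:}
Let $0<t\le t_0$, fix $j,l$, and write $W=W_{jl}$. Choose five consecutive intervals of length $\lfloor n/20\rfloor$ containing neither $j$ nor $l$. Let $J$ be the middle one, $J^+$ the union of the middle three, and $B$ the complement of $J^+$. Put
$$W^*=\E_{J^+}W,\qquad X=|\E_JF|=\big|\E_Je^{\ii t\Pi_JS}\big|,\qquad X^*=\E_BX.$$
By \eqref{e:W2}, $\|W-W^*\|_1\le Ce^{-cn}$. Since $|\nabla_BX|\le t\,\E_J|\nabla_B\Pi_JS|$, \eqref{e:far} gives $\|X-X^*\|_2\le Ce^{-cn}$. The variable $W^*$ does not depend on the coordinates in $J^+$, so $\E[W^*F]=\E[W^*\E_JF]$, and $W^*$ is independent of $X^*$. Therefore
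$$|\E[WF]|\le\E\big[|W^*|X\big]+Ce^{-cn}\le\|W\|_1\,\psi(J)^{1/2}+Ce^{-cn}.$$
Note also that $|\phi(t)|^2=\psi(\{1,\dots,n\})$. Combining \eqref{e:ode}, \eqref{e:main}, \eqref{e:W1} and Lemma \ref{l:decay}, we get
$$|\phi'(t)+ts^2\phi(t)|\le Cnt^{p-1}e^{-ct\sqrt n}+Ce^{-cn}.$$
For $f(u)=\phi(u/s)$ and $0\le u\le t_0s$, this becomes
$$|f'(u)+uf(u)|\le Cn^{1-p/2}u^{p-1}e^{-cu}+Ce^{-cn}.$$
Insert this bound in
\begin{equation}\label{e:solve}
f(u)-e^{-u^2/2}=\int_0^ue^{-(u^2-w^2)/2}\big(f'(w)+wf(w)\big)\,dw.
\end{equation}
Since $(u^2-w^2)/2\ge(u-w)^2/2\ge c(u-w)-c^2/2$, we find
$$|f(u)-e^{-u^2/2}|\le Cn^{1-p/2}u^pe^{-cu}+Cue^{-cn}.$$
Esseen's smoothing inequality \cite[Section XVI.3]{Fel} now gives
$$\Kol(S)\le C\int_0^{t_0s}|f(u)-e^{-u^2/2}|\,\frac{du}u+\frac C{t_0s}\le Cn^{1-p/2}.$$

\medskip\noindent{\bf The case $p=2$:}
Let $\epsilon(t)$ be the supremum of $\E[(\nabla_jS)^2\min(1,|t\nabla_jS|^2)]$ over all $j$ and all members of the sequence. This function is bounded, and it tends to $0$ as $t\to0$ by uniform integrability. By Cauchy--Schwarz, the middle term of \eqref{e:main} is at most $Cnt\,\epsilon(t)^{1/2}$. Here $q=4$ and $\|Q_l\|_4^4\le16t^2\epsilon(t)$, so \eqref{e:W1} gives $\sum_{j,l}\|W_{jl}\|_1\le Cnt\,\epsilon(t)^{1/4}$. By \eqref{e:ode},
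$$|f'(u)+uf(u)|\le Cu\,\epsilon(u/s)^{1/4}\qquad(0<u\le s).$$
Since $s\to\infty$, \eqref{e:solve} gives $f(u)\to e^{-u^2/2}$ for every $u$. So $S/s$ converges in law to a standard Gaussian. As $\Phi$ is continuous, $\Kol(S)\to0$.
\end{proof}

\end{document}
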